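\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prb}[thm]{Problem}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\RP}{\mathbb{RP}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\sgn}{sgn}

\title[Anisotropy on the moment curve and failure of the Lefschetz property]{Anisotropy on the moment curve, and the failure of the Lefschetz property outside characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in the Gorensteinification of the face ring of any $(d-1)$-cycle in characteristic $p$, every nonzero $u$ of degree $k\le d/pm$ satisfies $u^{pm}\ell^{d-pmk}\ne0$. Both the parameters and $\ell$ come from the moment curve. For $p=2$ this gives the hard Lefschetz theorem on the moment curve. We then show that the exponent $p$ cannot be replaced by $2$. For every odd prime $p$ there is a PL $3$-sphere with no anisotropic Artinian reduction in characteristic $p$, and a PL $6$-sphere with no Lefschetz element. In characteristic zero, both failures occur for rational homology spheres.
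\end{abstract}

\maketitle

\section{Introduction}

An Artinian reduction of a face ring is \emph{anisotropic} if nonzero homogeneous elements up to the middle degree have nonzero squares. Papadakis and Petrotou \cite{PP} established this property for generic reductions of spheres in characteristic two and deduced the Lefschetz property. It strengthens the biased pairing property of Adiprasito \cite{Adi}. For parameters on the moment curve, Adiprasito, Hou, Kiyohara, Koizumi and Stephenson proved the following version in characteristic $p$.

\begin{thm*}[{\cite[Theorem 1.1]{AHKKS}}]
Let $\mu$ be a $(d-1)$-cycle over a field of characteristic $p$. Suppose that the link of each face $\tau$ of its support with $0<|\tau|<d$ has one-dimensional top reduced homology. Then, for general parameters on the moment curve, $u^{pm}\neq0$ for all nonzero $u\in\B^k(\mu)$ with $pmk\le d$.
\end{thm*}

Here $\B$ is the Gorensteinification, recalled in Section~\ref{sec:prelim}. When all coefficients of the parameters are independent variables, more is known. Karu, Larson and Stapledon \cite{KLS} showed that $u^p\ell^{d-pk}\neq0$ for oriented pseudomanifolds, and the underlying identities were extended to other rings in \cite{AOPP,AKOPP,Poc}. These results leave three questions.

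\begin{enumerate}
\item Does the Lefschetz property hold on the moment curve \cite[Open Problem 7.4]{APP}?
\item Does anisotropy for squares hold in every characteristic \cite[Conjectures 6.1 and 6.2]{AHKKS}?
\item Does the Lefschetz property hold in every characteristic, as announced in \cite{APP}?
\end{enumerate}

Our main theorem strengthens the theorem above, and answers the first question for general points in characteristic two. For a complex of dimension $d-1$ with vertex set $V$ and a field $\Bbbk$, put
\begin{equation}\label{eq:moment}
K=\Bbbk(t_v:v\in V),\qquad \theta_i=\sum_{v\in V}t_v^i\,x_v\quad(1\le i\le d),\qquad \ell=\sum_{v\in V}x_v .
\end{equation}

\begin{thm}[Anisotropy with a Lefschetz element on the moment curve]\label{thm:main}
Let $\Bbbk$ have characteristic $p$, let $\mu$ be any nonzero $(d-1)$-cycle over $\Bbbk$, and use the parameters \eqref{eq:moment}. For $m\ge1$, $pmk\le d$ and every nonzero $u\in\B^k(\mu)$,
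\[u^{pm}\,\ell^{\,d-pmk}\ \neq\ 0 .\]
In particular, if $p=2$, then $\ell^{d-2k}:\B^k(\mu)\to\B^{d-k}(\mu)$ is an isomorphism for all $k\le d/2$.
\end{thm}

It is remarked in \cite{AHKKS}, without proof, that the hypothesis on links is removable. What we add beyond this is the factor $\ell^{d-pmk}$, using only one variable per vertex. The theorem lifts to characteristic zero.

\begin{cor}\label{cor:rat}
Let $\Delta$ be a homology $(d-1)$-sphere over $\F_p$, and let $\Bbbk$ have characteristic zero. Then, with the parameters \eqref{eq:moment}, $u^{pm}\ell^{d-pmk}\neq0$ for all nonzero $u\in\A^k(\Delta)$ with $pmk\le d$.
\end{cor}

Thus one prime divisor of the exponent suffices, while \cite[Theorem 1.3]{AHKKS} uses all of them. The second and third questions have negative answers, and no choice of parameters helps.

\begin{thm}[Failure of anisotropy]\label{thm:iso}
\leavevmode
\begin{enumerate}
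\item[(a)] For every odd prime $p$ there is a PL $3$-sphere such that every Artinian reduction of its face ring, over every field of characteristic $p$, contains a nonzero $u$ of degree two with $u^2=0$.
\item[(b)] Some triangulation of $\RP^3$ has this property over every field of characteristic different from two.
\end{enumerate}
\end{thm}

These face rings are reduced and Gorenstein, with Krull dimension and socle degree four. So both conjectures of \cite{AHKKS} are false, and the exponent $pm$ in Theorem~\ref{thm:main} cannot be replaced by $2$ for any odd $p$.

\begin{thm}[Failure of the Lefschetz property]\label{thm:lef}
Let $k\geq3$.
\begin{enumerate}
\item[(a)] For every odd prime $p$ there is a PL $2k$-sphere $\Sigma$ such that, for every Artinian reduction over every field of characteristic $p$ and every linear form $\ell$, the map
\[\ell:\A^k(\Sigma)\longrightarrow\A^{k+1}(\Sigma)\]
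is neither injective nor surjective.
\item[(b)] Some homology $2k$-sphere over $\Q$ has this property over every field of characteristic zero.
\end{enumerate}
\end{thm}

Together these results determine the characteristics in which the two properties hold.

\begin{cor}
Consider the assertion that each sphere in a given class has, over some extension of $\Bbbk$, an anisotropic Artinian reduction. For homology spheres over $\Bbbk$ it holds exactly when $\operatorname{char}\Bbbk=2$. For PL spheres it holds exactly when $\operatorname{char}\Bbbk\in\{0,2\}$. The same is true with the hard Lefschetz property in place of anisotropy.
\end{cor}

\begin{rem}
Theorem~\ref{thm:lef} contradicts the Lefschetz theorem for cycles over arbitrary infinite fields, as announced in \cite{APP} and quoted at the start of \cite{AHKKS}. It also rules out the Lefschetz property for all rational homology spheres, through which \cite{Adi} treats their face numbers. The results in characteristic two \cite{PP,APP,KX}, and hence the $g$-theorem for homology spheres over $\F_2$, are unaffected.
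\end{rem}

The proof of Theorem~\ref{thm:main} combines linear independence over $p$-th powers, as in \cite{PP}, with the Vandermonde determinant, as in \cite{AHKKS}. The descent on the exponent of $\ell$ is the one used in \cite{AOPP,AKOPP}. Theorem~\ref{thm:iso} identifies a square in the face ring with Simon's invariant of a spatial $K_5$ \cite{Sim,Tan}. Theorem~\ref{thm:lef} rests on the fact that the van Kampen obstruction has order two. The link between the Lefschetz property and embeddability goes back to Kalai and Sarkaria \cite{Kal}. Avramidi, Okun and Schreve \cite{AOS} used the insensitivity of the obstruction to odd torsion to disprove the mod $p$ Singer conjecture, and our proof of Theorem~\ref{thm:lef}(a) borrows that idea.

Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:vand} proves a lemma on Vandermonde determinants, from which Section~\ref{sec:estab} derives Theorem~\ref{thm:main} and Corollary~\ref{cor:rat}. Section~\ref{sec:iso} proves Theorem~\ref{thm:iso}, Section~\ref{sec:lef} proves Theorem~\ref{thm:lef}, and Section~\ref{sec:open} lists open problems.

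\section{Preliminaries}\label{sec:prelim}

\subsection{Gorensteinification}
Let $\Delta$ be a finite simplicial complex of dimension $d-1$ and $K$ a field. We record linear forms $\theta_i=\sum_v a_{v,i}x_v$, $1\le i\le d$, by vectors $a_v\in K^d$. They form a linear system of parameters $\Theta$ exactly when the vectors of each face are independent. The Artinian reduction $\A(\Delta)=K[\Delta]/(\Theta)$ is then spanned by the squarefree monomials $x_\sigma$, $\sigma\in\Delta$.

A face that occurs in a determinant or a chain carries an order, and juxtaposition means concatenation. Sums over faces use one order for each face, and their summands do not depend on it.

A nonzero reduced $(d-1)$-cycle $\mu=\sum\mu_F[F]$ determines a functional $\deg=\deg_\mu$ on $\A^d$ by
\[\deg(x_F)=\mu_F/\det(a_F).\]
Let $L_\mu$ be the kernel of the pairing $\A^k\times\A^{d-k}\to K$, $(u,w)\mapsto\deg(uw)$, summed over all $k$. It is an ideal, and the \textbf{Gorensteinification} $\B(\mu)=\A/L_\mu$ is a Poincar\'e duality algebra.

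A \textbf{homology sphere} over $K$ is a pure complex in which the link of every face, including the empty face, has the $K$-homology of a sphere of its dimension. In this case $\A=\B$, and $\dim\A^i=h_i=h_{d-i}$.

\subsection{Degree map}
We use Lee's formula in the following form.

\begin{lem}[{\cite[Theorem 11]{Lee}; see \cite[Section 2.2]{AHKKS} for cycles}]\label{lem:lee}
Let $\rho\in K^d$. For each face $F$ with $d$ vertices write $\rho=\sum_{v\in F}\xi_{F,v}a_v$, and put $\xi_{F,v}=0$ for $v\notin F$. If $\xi_{F,v}\ne0$ whenever $v\in F$, then every polynomial $f$ of degree $d$ satisfies
\[\deg(f)=\sum_F\frac{\mu_F}{\det(a_F)}\cdot\frac{f(\xi_F)}{\prod_{v\in F}\xi_{F,v}}.\]
\end{lem}

\subsection{Embedded complexes}
Part (a) of the next lemma is the theorem of Adiprasito and Pat\'akov\'a \cite{AP}. We recall their argument because it also gives the other two parts.

\begin{lem}\label{lem:straight}
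Let $T$ be a simplicial complex containing a subdivision of a simplicial complex $X$.
\begin{enumerate}
\item[(a)] If $T$ is a closed PL manifold, then $X$ is a subcomplex of a PL triangulation $\Sigma$ of that manifold.
\item[(b)] If moreover $\dim T=3$ and $X$ is a graph, then $\Sigma$ can be chosen with a homeomorphism $|\Sigma|\to|T|$ that takes each vertex and edge of $X$ to its given image.
\item[(c)] If $T$ is a homology sphere over $\Q$, then $X$ is a subcomplex of a homology sphere over $\Q$ of the same dimension.
\end{enumerate}
\end{lem}

\begin{proof}
By theorems of Alexander and Newman (see \cite{AP}), a subdivision of $X$ can be turned into $X$ by edge subdivisions and by contractions of edges $aw$ satisfying the link condition $\lk a\cap\lk w=\lk aw$. Subdivisions extend to $T$.

Before contracting an edge $aw$ of the current subcomplex $X_1$, subdivide all faces outside $X_1$ barycentrically, twice. After the first round $X_1$ is induced. After the second, a face outside $X_1$ consists of a face of $X_1$ and the barycenters of a chain $\tau_1\subset\dots\subset\tau_r$. The vertices of $X_1$ that it contains or can be joined to are those of the simplex $\tau_1\cap X_1$. Hence the link condition passes from $X_1$ to $T$. Such a contraction preserves the PL type of a closed manifold \cite{Nev}. It also preserves homology spheres, by the Mayer--Vietoris argument of \cite[Proposition 2.3]{NN}. This proves (a) and (c).

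In (b) we only contract a subdivision vertex $w$ to one of its two neighbors $a,b$ in $X_1$. Here $ab\notin T$, since $X$ is a simple graph and $X_1$ is induced. Let $\Lambda=\lk_Tw$. The contraction replaces the ball $w*\Lambda$ by the ball $a*(\Lambda-a)$ with the same boundary, and the arc $awb$ by the arc $ab$. Both arcs are unknotted in their balls, so the identity of $\Lambda$ extends to a homeomorphism of pairs.
\end{proof}

We need two classical embedding theorems. For a space $Y$, let $\overline Y$ be the space of unordered pairs of distinct points. The \textbf{van Kampen obstruction} of a $k$-complex $X$ is the pullback to $H^{2k}(\overline X;\Z)$ of the generator of $H^{2k}(\RP^\infty;\Z)=\Z/2$, along the map classifying the double cover by ordered pairs.

\begin{thm}\label{thm:vk}
Let $X$ be a complex of dimension $k\geq3$.
\begin{enumerate}
\item[(a)] If the van Kampen obstruction of $X$ vanishes, then $X$ embeds piecewise linearly in $\mathbb R^{2k}$ \cite{Sha,Wu}; see also \cite{FKT,Mel}.
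\item[(b)] Let $f$ be a general position map from $X$ to a closed simply connected PL $2k$-manifold. If the algebraic intersection number $f(\alpha)\cdot f(\beta)$ vanishes for all disjoint $k$-faces $\alpha,\beta$, then $f$ is homotopic to a PL embedding \cite{Har,Joh}; see also \cite[Section 2]{Sko}.
\end{enumerate}
\end{thm}

\section{Lemma on Vandermonde determinants}\label{sec:vand}

In this section we use the parameters \eqref{eq:moment}. For an ordered set $F=(v_1,\dots,v_n)$ write $t_F=\prod_i t_{v_i}$ and $\delta(F)=\prod_{i<j}(t_{v_j}-t_{v_i})$. Take $\rho=(0,\dots,0,1)$ in Lemma~\ref{lem:lee}. For $|F|=d$, Lagrange interpolation gives
\[\xi_{F,v}=\frac1{t_v\prod_{w\in F\setminus v}(t_v-t_w)},\qquad \ell(\xi_F)=\frac{(-1)^{d-1}}{t_F}.\]
Since $\det(a_F)=t_F\delta(F)$, Lee's formula becomes
\[\deg(f)=(-1)^{\binom d2}\sum_F\mu_F\,\delta(F)\,f(\xi_F).\]
If $F=H\iota$, then $\delta(F)=\delta(H)\delta(\iota)\prod_{v\in\iota,\,w\in H}(t_v-t_w)$, and the last product cancels against the denominator of $\prod_{v\in\iota}\xi_{F,v}$. So for a face $\iota$ and a polynomial $f$ of degree $d-|\iota|-r$,
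\begin{equation}\label{eq:link}
\deg(f\,\ell^r x_\iota)=c\sum_{H}\mu_{H\iota}\,\delta(H)\,t_H^{-r}\,f(\xi_{H\iota}),
\end{equation}
where $H$ runs over the faces of $\lk\iota$ with $d-|\iota|$ vertices, and $c\in K^\times$ depends only on $d$, $\iota$ and $r$.

Assume now that $\Bbbk$ is perfect of characteristic $p$. Let $\nu$ be the cycle with coefficients $\nu_F=\mu_F^{1/p}$.

\begin{lem}\label{lem:key}
Let $u\in\A^k$ and $r\geq 0$ with $pk+r\le d$, and put $j=\lfloor r/p\rfloor$. If $u^p\ell^r\in L_\mu$, then $u\ell^j\in L_\nu$.
\end{lem}

\begin{proof}
Let $\tau$ be a face with $d-k-j$ vertices. We must show that $\deg_\nu(u\ell^jx_\tau)=0$. Choose $\iota\subseteq\tau$ with $d-pk-r$ vertices. For a set $I$ of integers and an ordered set $H$ of $|I|$ vertices, put $D_I(H)=\det(t_v^i)_{i\in I,v\in H}$. With $I=\{-r,\dots,pk-1\}$ we have $\delta(H)t_H^{-r}=D_I(H)$. So the hypothesis and \eqref{eq:link} give
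\[\sum_H\mu_{H\iota}\,D_I(H)\,u(\xi_{H\iota})^p=0.\]
Let $I_0=\{-pj,\dots,p(k-1)\}$ consist of the $k+j$ multiples of $p$ in $I$, and let $I_1=I\setminus I_0$. Then $D_{I_0}(G)=(\delta(G)t_G^{-j})^p$. Laplace expansion along the rows $I_0$ turns the last equation into
\[\sum_\eta D_{I_1}(\eta)\,w_\eta^{\,p}=0,\qquad\text{where}\quad w_\eta=\sum_G\nu_{G\eta\iota}\,\delta(G)\,t_G^{-j}\,u(\xi_{G\eta\iota}).\]
Here $\eta$ runs over the faces of $\lk\iota$ with $|I_1|$ vertices. The signs of the expansion are absorbed by reordering $H$ as $G\eta$.

The monomials $t^e$ with $0\le e_v<p$ form a basis of $K$ over $K^p$. Each $D_{I_1}(\eta)$ is a nonzero Laurent polynomial, and in each of its monomials the exponent of $t_v$ is prime to $p$ exactly for $v\in\eta$. It therefore lies in the $K^p$-span of the basis monomials with support $\eta$. So the $D_{I_1}(\eta)$ are linearly independent over $K^p$, and all $w_\eta$ vanish. For $\eta=\tau\setminus\iota$, equation \eqref{eq:link} shows that $w_\eta$ is a nonzero multiple of $\deg_\nu(u\ell^jx_\tau)$.
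\end{proof}

\section{Establishing anisotropy with a Lefschetz element}\label{sec:estab}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The kernel of a pairing commutes with field extension, so we may assume that $\Bbbk$ is perfect.

We first claim that $L_\mu^k=L_\nu^k$ whenever $pk\le d$. If $u\in L^k_\mu$, then $u^p\in L_\mu$, and Lemma~\ref{lem:key} with $r=0$ gives $u\in L_\nu$. On the other hand, the automorphism of $K$ that fixes each $t_v$ and takes $p$-th roots on $\Bbbk$ induces a semilinear automorphism of $\A$ carrying $L_\mu$ to $L_\nu$. So the two spaces have the same dimension, and the claim follows.

Next let $m=1$ and $0\ne u\in\B^k(\mu)$. Suppose that $u^p\ell^r=0$ for some $r\le d-pk$, and take $r$ minimal. Put $j=\lfloor r/p\rfloor$. Since $p(k+j)\le d$, the lemma and the claim give $u\ell^j=0$ in $\B(\mu)$. Hence $u^p\ell^j=0$, and minimality forces $j=r=0$. Then $u=0$, a contradiction.

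For $m>1$ we use induction. As $m'=\lceil m/p\rceil<m$, we know that $u^{pm'}\neq0$. As $pm'\geq m$, it follows that $u^m\ne0$. Now apply the case $m=1$ to $u^m$.

Finally, for $p=2$ the nonvanishing of $u^2\ell^{d-2k}$ shows that $\ell^{d-2k}$ is injective on $\B^k(\mu)$. It is bijective by Poincar\'e duality.
\end{proof}

We pass to characteristic zero by specialization, following \cite{KX,KLS}.

\begin{proof}[Proof of Corollary \ref{cor:rat}]
Choose a valuation ring of $\Bbbk$ whose residue field $\kappa$ has characteristic $p$. Its Gauss extension $\mathcal O\subset K$ has residue field $\kappa(t_v:v\in V)$. The complex $\Delta$ is a homology sphere over both $\Bbbk$ and $\kappa$. So the $i$-th graded piece of $\mathcal O[\Delta]/(\Theta)$ has dimension $h_i$ over both the fraction field and the residue field, and is therefore free. After scaling, $u$ lies in this ring and has nonzero reduction. By Theorem~\ref{thm:main}, so does $u^{pm}\ell^{d-pmk}$. By freeness this element is nonzero over $K$.
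\end{proof}

\section{Isotropic elements in dimension three}\label{sec:iso}

\subsection{Lemma on the deleted join}
In this subsection $K$ and $\Theta$ are arbitrary. A \textbf{stress} of degree $i$ is a linear functional $\omega$ on $\A^i$. For homogeneous $f$ we write $f\omega$ for the stress $g\mapsto\omega(fg)$. Stresses can be viewed as cycles with coefficients in an exterior power \cite{Lee,TW}, and we express their product through the join of these cycles.

The \textbf{deleted join} $D(\Delta)$ has vertices $v$ and $v'$ for $v\in V$, and faces $\sigma\cup\tau'$ for disjoint $\sigma,\tau\in\Delta$. We regard $\mu$ as a cycle on the unprimed vertices. For stresses $\omega,\eta$ of degrees $i$ and $d-i$, put
\[J(\omega,\eta)=\sum_{|\sigma|=i,\ |\tau|=d-i}\omega(x_\sigma)\,\eta(x_\tau)\,\det(a_\sigma,a_\tau)\,[\sigma\tau'].\]
The determinant vanishes when $\sigma$ meets $\tau$, so this is a chain in $D(\Delta)$. It is a cycle. Indeed, for $|\sigma_0|=i-1$ the coefficient of $[\sigma_0\tau']$ in its boundary is
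\[\eta(x_\tau)\det\Big(\sum_{w\in V}\omega(x_wx_{\sigma_0})\,a_w,\ a_{\sigma_0},\ a_\tau\Big),\]
and the first column is zero because $\omega$ kills $\theta_1x_{\sigma_0},\dots,\theta_dx_{\sigma_0}$. The other coefficients vanish in the same way.

\begin{lem}\label{lem:join}
For $u\in\A^k$ and $w\in\A^{d-k}$, the cycles $J(u\deg,w\deg)$ and $(-1)^k\deg(uw)\,\mu$ are homologous in $D(\Delta)$.
\end{lem}

\begin{proof}
Let $\omega,\eta$ be stresses of degrees $i+1$ and $j+1$, where $i+j+1=d$, and let $v$ be a vertex. Put
\[Z=\sum_{|\sigma|=i,\ |\tau|=j}\omega(x_vx_\sigma)\,\eta(x_vx_\tau)\,\det(a_v,a_\sigma,a_\tau)\,[\sigma\tau'].\]
This is a chain in $D(\lk v)$, and it is a cycle by the computation above.

The terms of $J(x_v\omega,\eta)$ with $v\in\tau$ add up to the cone $v'*Z$. Every other nonzero term has $\sigma\cup v\in\Delta$ and $v\notin\tau$, so it lies in the closed star of $v$ in $D(\Delta)$. Thus $J(x_v\omega,\eta)-(v'*Z-v*Z)$ is a cycle in that star, and hence a boundary. In the same way, the terms of $J(\omega,x_v\eta)$ with $v\in\sigma$ add up to $v*Z$, and $J(\omega,x_v\eta)$ is homologous to $v*Z-v'*Z$.

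So moving one variable from the first argument of $J$ to the second changes the sign of the homology class. Moving all of $u$ gives $(-1)^kJ(\deg,uw\deg)$. Finally, $J(\deg,uw\deg)=\deg(uw)\,\mu$ by the definition of $\deg$.
\end{proof}

\subsection{Simon's invariant}
Let $Y$ be a closed oriented $3$-manifold with the homology of $S^3$ over $R$, where $R$ is $\Z$ or a field. Let $D(Y)$ be the complement in the join $Y*Y$ of the diagonal $\{\frac12y+\frac12y:y\in Y\}$. It contains the deleted join of every triangulation of $Y$.

Since $Y*Y$ has the homology of $S^7$ over $R$, the Thom isomorphism gives
\[H_3(D(Y);R)\cong H_4(Y*Y,D(Y);R)\cong R.\]
The class of a cycle is the intersection number of the diagonal with a chain that it bounds. The first copy of $Y$ bounds a cone $Y*y_0$ that meets the diagonal once, so it is a generator $[Y]$. For disjoint oriented circles $\alpha,\beta\subset S^3$, the class of $\alpha*\beta$ is their linking number, up to a universal sign.

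Let $K_5$ be the complete graph on $W=\{1,\dots,5\}$. Its deleted join carries the integral cycle
\[\zeta=\sum_{\sigma,\tau}\sgn(w\sigma\tau)\,[\sigma\tau'],\]
where $(\sigma,\tau)$ runs over ordered pairs of disjoint edges and $w$ is the fifth vertex. For an embedding $f:K_5\to Y$ define $s(f)\in R$ by $(f*f)_*\zeta=s(f)[Y]$. For $Y=S^3$ and $R=\Z$ this is Simon's invariant, up to sign \cite{Sim,Tan}.

\begin{prp}\label{prp:simon}
Let $\Sigma$ be a triangulated $3$-manifold that is a homology sphere over $K$, and let $f:K_5\to\Sigma$ be the inclusion of a subcomplex. If $s(f)=0$ in $K$, then every Artinian reduction of $K[\Sigma]$ contains a nonzero $u\in\A^2$ with $u^2=0$.
\end{prp}

\begin{proof}
Choose a nonzero $\lambda\in K^V$ supported on $W$ with $\sum\lambda_va_v=0$. Any two vertices of $W$ span an edge, so $\omega(g)=g(\lambda)$ defines a nonzero stress of degree two. By Poincar\'e duality, $\omega=u\deg$ for a nonzero $u\in\A^2$.

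By Cramer's rule there is $c\in K$ with $\det(a_\sigma,a_\tau)=c\,\sgn(w\sigma\tau)\lambda_w$ for all disjoint edges $\sigma,\tau$ of $K_5$. (If the five vectors do not span $K^4$, then $c=0$.) Therefore $J(\omega,\omega)=c\,\lambda_1\cdots\lambda_5\,\zeta$. Lemma~\ref{lem:join} now gives
\[\deg(u^2)=c\,\lambda_1\cdots\lambda_5\;s(f)=0.\]
Since $\deg$ is injective on $\A^4$, we have $u^2=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
By Lemma~\ref{lem:straight}(b) and Proposition~\ref{prp:simon}, it suffices to find PL embeddings of $K_5$ whose invariant vanishes in $K$.

(a) Start with the graph of the boundary of the $4$-simplex. The Artinian reductions of this sphere are isomorphic to $K[y]/(y^5)$, where no nonzero element of degree two has square zero. Proposition~\ref{prp:simon} in characteristic two shows that $s(f)$ is odd.

Fix an edge $\sigma$. The edges disjoint from it form a triangle $\gamma$. Replace $f(\sigma)$ by its band sum with a small meridian $\alpha$ of one edge of $\gamma$. For a suitable orientation of $\gamma$, the terms of $\zeta$ involving $\sigma$ are $\sigma*\gamma+\gamma*\sigma$. So the class of $\zeta$ changes by that of $\alpha*\gamma+\gamma*\alpha$. Linking numbers of circles are symmetric, so $s(f)$ changes by $\pm2$, and both signs are available by reversing $\alpha$. Repeating this move, we reach $s(f)=p$.

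(b) The space $\RP^3$ is a homology sphere over $K$. Embed $K_5$ in $\RP^2\subset\RP^3$. The reflection in $\RP^2$ fixes the graph pointwise and reverses the orientation of $\RP^3$. On $H_3(D(\RP^3);K)$ it therefore fixes the class of $\zeta$ and negates the generator. Hence $2s(f)=0$.
\end{proof}

\section{Failure of the Lefschetz property}\label{sec:lef}

Fix $k\geq3$ and $d=2k+1$. For a homology $2k$-sphere $\Sigma$ we have $\dim\A^k=\dim\A^{k+1}$, so it suffices to show that $\ell$ is not surjective. For any subcomplex $X\subseteq\Sigma$, the cokernel of $\ell:\A^k\to\A^{k+1}$ maps onto $(K[X]/(\Theta,\ell))_{k+1}$. We will find $k$-dimensional subcomplexes for which this space is nonzero for all choices of $2k+2$ linear forms.

\subsection{Odd characteristic}
Embed the Moore space $P=S^{k-1}\cup_pe^k$ in $S^{2k+1}$ by general position, and let $M$ be the triangulated boundary of a regular neighborhood. It is a closed orientable PL $2k$-manifold. The Mayer--Vietoris sequence and Alexander duality give, over any field,
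\[\widetilde H_i(M)\cong\widetilde H_i(P)\oplus\widetilde H^{2k-i}(P)\qquad(i<2k).\]
As $p$ is odd, $M$ is a homology sphere over $\F_2$. Its reduced Betti numbers over $\F_p$ satisfy $\beta_i=0$ for $i\le k-2$ and $\beta_{k-1}=1$. Let $X$ be the $k$-skeleton of $M$.

\begin{lem}\label{lem:count}
Over a field $K$ of characteristic $p$, any linear forms $\theta_1,\dots,\theta_d,\ell$ satisfy
\[\dim\big(K[X]/(\Theta,\ell)\big)_{k+1}\geq\binom{2k+1}{k}.\]
\end{lem}

\begin{proof}
The left side is the corank of a matrix, and it is smallest when the coefficients of the forms are independent variables. In that case $\Theta$ is a linear system of parameters for $M$, and the face rings of $X$ and $M$ agree up to degree $k+1$. Schenzel's formula for manifolds \cite{Sch} states that
\[\dim\A^j(M)=h_j(M)+\binom dj\sum_{i=1}^{j-1}(-1)^{j-i-1}\beta_{i-1}.\]
Thus $\dim\A^k(M)=h_k(M)$ and $\dim\A^{k+1}(M)=h_{k+1}(M)+\binom{2k+1}{k+1}$. Since $M$ is a homology sphere over $\F_2$, we have $h_k(M)=h_{k+1}(M)$. The cokernel of $\ell$ has dimension at least the difference of the two dimensions.
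\end{proof}

\begin{lem}\label{lem:embed}
The complex $X$ embeds piecewise linearly in $S^{2k}$.
\end{lem}

\begin{proof}
Remove from $M$ a point outside $X$. The resulting open manifold $U$ is orientable and acyclic over $\F_2$. Let $\widetilde U$ be the complement of the diagonal in $U\times U$. The Thom isomorphism $H_i(U\times U,\widetilde U)\cong H_{i-2k}(U)$ shows that $\widetilde U$ has finitely generated integral homology, and has the $\F_2$-homology of $S^{2k-1}$.

Consider the Gysin sequence of the double cover $\widetilde U\to\overline U$. It shows that multiplication by the class of the cover is injective on $H^i(\overline U;\F_2)$ for all $i\geq2k$. As $\overline U$ is a finite-dimensional manifold, these groups vanish. In particular, multiplication by $2$ is surjective on $H^{2k}(\overline U;\Z)$. This group is finitely generated, by the spectral sequence of the cover, so it is finite of odd order.

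The generator of $H^{2k}(\RP^\infty;\Z)$ has order two, so it pulls back to zero on $\overline U$, and hence on $\overline X\subset\overline U$. Now apply Theorem~\ref{thm:vk}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lef}(a)]
By Lemmas~\ref{lem:embed} and \ref{lem:straight}(a), $X$ is a subcomplex of a PL $2k$-sphere. By Lemma~\ref{lem:count}, the cokernel of every $\ell$ on this sphere is nonzero.
\end{proof}

\subsection{Characteristic zero}
Now let $X$ be the van Kampen--Flores complex, that is, the $k$-skeleton of the simplex on a set $W$ of $2k+3$ vertices. Any $2k+2$ linear forms have a common zero $\lambda\neq0$ in $K^W$, and evaluation at $\lambda$ is a nonzero functional on $(K[X]/(\Theta,\ell))_{k+1}$. So Theorem~\ref{thm:lef}(b) follows from the next statement.

\begin{prp}\label{prp:flores}
The complex $X$ is a subcomplex of a homology $2k$-sphere over $\Q$.
\end{prp}

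We will embed $X$ in a manifold, represent the middle homology by spheres that touch $X$ only at vertices, and collapse these spheres. Put $\epsilon=(-1)^k$ and $Z=Z_k(X;\Q)$. For $v\in W$ let $X-v$ be the deletion of $v$, and let $Z_v=Z/Z_k(X-v;\Q)$.

\begin{lem}\label{lem:forms}
Every $\epsilon$-symmetric bilinear form $Q$ on $Z$ is a sum $\sum_{v\in W}Q_v$, where $Q_v$ is pulled back from an $\epsilon$-symmetric form on $Z_v$.
\end{lem}

\begin{proof}
Write $z_\alpha$ for the coefficient of an ordered $k$-face $\alpha$ in $z\in Z$. The forms
\[[\alpha|\beta](z,z')=z_\alpha z'_\beta+\epsilon\,z_\beta z'_\alpha\]
span all $\epsilon$-symmetric forms. If $v\in\alpha\cap\beta$, then $[\alpha|\beta]$ is pulled back from $Z_v$. We work modulo the span of these forms, and show that $[\alpha|\beta]\equiv0$ for disjoint $\alpha,\beta$ as well.

Let $w$ be the remaining vertex, and regard $[\alpha|\beta]$ as a function of the ordering $w\alpha\beta$ of $W$. If $\alpha=a\rho$, the cycle condition $\sum_{x\notin\rho}z_{x\rho}=0$ gives $[a\rho|\beta]+[w\rho|\beta]\equiv0$. The same holds for the other entries of $\alpha$ and of $\beta$. So the function changes sign under every transposition involving the first position. These generate the symmetric group, so the function is alternating. Exchanging $\alpha$ and $\beta$ takes $k+1$ transpositions, whence $[\beta|\alpha]\equiv-\epsilon[\alpha|\beta]$. But $[\beta|\alpha]=\epsilon[\alpha|\beta]$ by definition, so $2[\alpha|\beta]\equiv0$.
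\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:flores}]
\emph{Step 1: embedding in a manifold.}
Take a general position map $X\to S^{2k}$. Replace a small ball around each double point by a punctured $S^k\times S^k$, in which the two boundary spheres of the sheets bound disjoint discs. Then take a connected sum with the pair $(S^k\times S^k,\,S^k\times\mathrm{pt})$ at an interior point of each $k$-face. We obtain an embedding of $X$ in a connected sum $Y$ of copies of $S^k\times S^k$. The second operation makes the induced map $\psi:Z\to H_k(Y;\Q)$ injective. We may add further summands to $Y$ away from $X$.

\emph{Step 2: splitting the homology.}
Apply Lemma~\ref{lem:forms} to the intersection form $Q(z,z')=\psi(z)\cdot\psi(z')$. Give $E_v=Z_v\oplus Z_v^*$ the form
\[\langle(z,\phi),(z',\phi')\rangle=Q_v(z,z')+\phi(z')+\epsilon\,\phi'(z).\]
It is nondegenerate with $Z_v^*$ totally isotropic, so it is hyperbolic. The natural map $\varphi:Z\to\bigoplus_v Z_v\subset\bigoplus_vE_v$ is injective and pulls the orthogonal sum of these forms back to $Q$.

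Add hyperbolic planes to one $E_v$, or summands to $Y$, so that the hyperbolic spaces $\bigoplus_vE_v$ and $H_k(Y;\Q)$ have the same dimension. By Witt's extension theorem there is an isometry between them that takes $\varphi$ to $\psi$. This gives an orthogonal decomposition
\[H_k(Y;\Q)=\bigoplus_{v\in W}E_v,\qquad E_v\perp\psi\big(Z_k(X-v;\Q)\big).\]
Choose a basis $e_1,\dots,e_n$ of $H_k(Y;\Q)$ consisting of integral classes, with $e_i\in E_{v_i}$.

\emph{Step 3: representing the basis by spheres.}
Form a complex $X^+$ by attaching to $X$, for each $i$, a copy $S_i$ of the boundary of the $(k+1)$-simplex at the single vertex $v_i$. Fix a $k$-face $\sigma_i$ of $S_i$ containing $v_i$. Extend the embedding of $X$ to $X^+$, placing $S_i$ in a small ball around $v_i$. By the Hurewicz theorem, $e_i$ is represented by a map of $S^k$, which we take in general position and away from these balls. Join it to $\sigma_i$ by a thin tube. We obtain a map $f:X^+\to Y$ under which $S_i$ represents $e_i$.

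Among pairs of disjoint $k$-faces, only two kinds can now intersect. The first is $\sigma_i,\sigma_j$ with $v_i\neq v_j$, and here $f(\sigma_i)\cdot f(\sigma_j)=e_i\cdot e_j=0$. The second is $\sigma_i,\beta$ with $\beta\in X-v_i$. The cochain $\beta\mapsto f(\sigma_i)\cdot f(\beta)$ on $X-v_i$ vanishes on cycles by Step 2. As $H_{k-1}(X-v_i;\Z)=0$, it is an integral coboundary.

Tubing $\sigma_i$ to a small $k$-sphere that links a $(k-1)$-face $\rho$ of $X-v_i$ changes this cochain by the coboundary of $\rho$, with either sign. It changes neither the class of $S_i$ nor any other intersection number of disjoint faces. So we can make all these numbers zero. By Theorem~\ref{thm:vk}(b), there is a PL embedding $X^+\subset Y$ in which $S_i$ represents $e_i$.

\emph{Step 4: collapsing the spheres.}
Let $P_v$ be the union of the $S_i$ with $v_i=v$. The $P_v$ are disjoint wedges of $k$-spheres, and $P_v\cap X=\{v\}$. Triangulate $Y$ so that $X^+$ is subdivided into a subcomplex and $\bigcup_vP_v$ is induced. Let $N_v$ be the derived neighborhood of $P_v$.

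The intersection form on $H_k(N_v;\Q)=E_v$ is nondegenerate. Hence $H_k(N_v;\Q)\to H_k(N_v,\partial N_v;\Q)$ is an isomorphism. Lefschetz duality and the sequence of the pair then show that the manifold $\partial N_v$ has the rational homology of $S^{2k-1}$.

Replace each $N_v$ by the cone $v*\partial N_v$, and call the result $T$. All links of nonempty faces of $T$ are rational homology spheres. Up to homotopy, $T$ arises from $Y$ by attaching $(k+1)$-cells along the $S_i$. Since the $e_i$ form a basis, $T$ has the rational homology of $S^{2k}$. Finally, $X\cap N_v$ is the cone with apex $v$ over $X\cap\partial N_v$, so $T$ still contains a subdivision of $X$. Lemma~\ref{lem:straight}(c) completes the proof.
\end{proof}

\section{Open problems}\label{sec:open}

Theorem~\ref{thm:iso} shows that the exponent two fails in odd characteristic. We do not know what happens for the other exponents prime to $p$.

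\begin{prb}
Let $m\geq3$ be prime to $p$. Is there a $(d-1)$-cycle in characteristic $p$ whose generic Gorensteinification contains a nonzero $u$ of degree $k\le d/m$ with $u^m=0$?
\end{prb}

Our examples without Lefschetz elements need $k\ge3$, because the van Kampen obstruction is incomplete for $2$-complexes \cite{FKT}.

\begin{prb}
Does every PL $4$-sphere have the Lefschetz property in odd characteristic?
\end{prb}

Theorem~\ref{thm:lef}(b) concerns the face ring, and we draw no conclusion from it about face numbers.

\begin{prb}
Is there a homology sphere over $\Q$ whose $g$-vector violates McMullen's conditions?
\end{prb}

\begin{thebibliography}{99}

\bibitem{Adi} K. Adiprasito, \emph{Combinatorial Lefschetz theorems beyond positivity}, arXiv:1812.10454.

\bibitem{AHKKS} K. Adiprasito, K. Hou, D. Kiyohara, D. Koizumi and M. Stephenson, \emph{$p$-anisotropy on the moment curve for homology manifolds and cycles}, arXiv preprint, February 2025.

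\bibitem{AKOPP} K. Adiprasito, E. Katz, R. Oba, S. Papadakis and V. Petrotou, \emph{Frobenius identities for the volume map on Cohen--Macaulay rings}, arXiv:2605.02479.

\bibitem{AOPP} K. Adiprasito, R. Oba, S. Papadakis and V. Petrotou, \emph{Parseval--Rayleigh identities for homogeneous complete intersections}, arXiv:2511.05288.

\bibitem{APP} K. Adiprasito, S. Papadakis and V. Petrotou, \emph{Anisotropy, biased pairings, and the Lefschetz property for pseudomanifolds and cycles}, arXiv:2101.07245.

\bibitem{AP} K. Adiprasito and Z. Pat\'akov\'a, \emph{A higher-dimensional version of F\'ary's theorem}, arXiv:2404.12265.

\bibitem{AOS} G. Avramidi, B. Okun and K. Schreve, \emph{Mod $p$ and torsion homology growth in nonpositive curvature}, Invent. Math. 226 (2021).

\bibitem{FKT} M. Freedman, V. Krushkal and P. Teichner, \emph{Van Kampen's embedding obstruction is incomplete for $2$-complexes in $\mathbb R^4$}, Math. Res. Lett. 1 (1994).

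\bibitem{Har} L. S. Harris, \emph{Intersections and embeddings of polyhedra}, Topology 8 (1969).

\bibitem{Joh} C. M. Johnson, \emph{An obstruction to embedding a simplicial $n$-complex into a $2n$-manifold}, Topology Appl. 122 (2002).

\bibitem{Kal} G. Kalai, \emph{Algebraic shifting}, Adv. Stud. Pure Math. 33 (2002).

\bibitem{KLS} K. Karu, M. Larson and A. Stapledon, \emph{Differential operators, anisotropy, and simplicial spheres}, arXiv:2412.04561.

\bibitem{KX} K. Karu and E. Xiao, \emph{On the anisotropy theorem of Papadakis and Petrotou}, Algebr. Comb. 6 (2023), 1313--1330.

\bibitem{Lee} C. W. Lee, \emph{P.L.-spheres, convex polytopes, and stress}, Discrete Comput. Geom. 15 (1996).

\bibitem{Mel} S. Melikhov, \emph{The van Kampen obstruction and its relatives}, Proc. Steklov Inst. Math. 266 (2009).

\bibitem{Nev} E. Nevo, \emph{Higher minors and Van Kampen's obstruction}, Math. Scand. 101 (2007).

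\bibitem{NN} E. Nevo and E. Novinsky, \emph{A characterization of simplicial polytopes with $g_2=1$}, J. Combin. Theory Ser. A 118 (2011).

\bibitem{PP} S. Papadakis and V. Petrotou, \emph{The characteristic 2 anisotropicity of simplicial spheres}, arXiv:2012.09815.

\bibitem{Poc} M. Pochekai, \emph{Parseval--Rayleigh identities for graded Artinian Gorenstein algebras}, arXiv:2604.27631.

\bibitem{Sch} P. Schenzel, \emph{On the number of faces of simplicial complexes and the purity of Frobenius}, Math. Z. 178 (1981).

\bibitem{Sha} A. Shapiro, \emph{Obstructions to the imbedding of a complex in a Euclidean space. I}, Ann. of Math. 66 (1957).

\bibitem{Sim} J. Simon, \emph{Topological chirality of certain molecules}, Topology 25 (1986).

\bibitem{Sko} A. Skopenkov, \emph{Embeddings of $k$-complexes in $2k$-manifolds, and minimum rank of partial symmetric matrices}, arXiv:2112.06636.

\bibitem{Tan} K. Taniyama, \emph{Homology classification of spatial embeddings of a graph}, Topology Appl. 65 (1995).

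\bibitem{TW} T.-S. Tay and W. Whiteley, \emph{A homological interpretation of skeletal rigidity}, Adv. in Appl. Math. 25 (2000).

\bibitem{Wu} W.-T. Wu, \emph{A theory of imbedding, immersion, and isotopy of polytopes in a Euclidean space}, Science Press, 1965.

\end{thebibliography}

\end{document}
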